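\documentclass[10pt,a4paper]{article}
\usepackage[left=3cm,right=3cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,booktabs,algorithm,algpseudocode,hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bO}{\mathcal{O}}
\newcommand{\prox}{\operatorname{prox}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}

\title{Randomization Beats Every Deterministic First-Order Method\\ under Quadratic Growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On convex composite problems with quadratic growth, accelerated methods converge at a rate $\bO(e^{-K\sqrt{\kappa}\,n})$, where $\kappa=\mu/L$ is the ratio of the growth parameter to the Lipschitz constant. We prove that the best possible $K$ depends on whether the method may toss coins. For small $\kappa$, no deterministic first-order method has $K>0.834$, even on smooth problems and even if it is adaptive and knows $L$, $\mu$ and the optimal value. On the other hand, a proximal momentum method whose schedule is rewound at random, independently of the objective, achieves $K=0.835$ for an arbitrary set of minimizers. The ratio between the deterministic and the randomized minimax errors thus grows exponentially with $n$. The best deterministic constant lies in $[0.829,0.834]$, whereas the bounds previously available were $2-\sqrt2\approx0.586$ (for a unique minimizer) and $2$. A parameter-free version of the randomized method attains the exponent $0.835$ almost surely as $n\to\infty$.
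\end{abstract}

\section{Introduction}\label{sec:intro}

Consider the problem
\begin{equation}\label{eq:problem}
\min_{x}~F(x):=f(x)+h(x),
\end{equation}
where $f$ is convex with $L$-Lipschitz gradient and $h$ is convex with a computable proximal operator. Suppose that $F$ grows quadratically, with parameter $\mu$, away from its set of minimizers, and let $\kappa=\mu/L$. Suitable variants of FISTA \cite{BT} then reduce the error at a rate $\bO(e^{-K\sqrt\kappa\,n})$. The dependence on $\kappa$ is optimal \cite{NY}, so methods are compared through the constant $K$.

Restarting FISTA with the best period gives $K=1/e$ \cite{NNG}. The adaptive restarts of \cite{Alamo} and \cite{RG} give $\ln(15)/(4e)$ and $1/(2\sqrt2)$ without using $\mu$. The Free-FISTA algorithm of Aujol, Calatroni, Dossal, Labarri\`ere and Rondepierre \cite{Free}, which is our starting point, uses neither $\mu$ nor $L$ and has $K$ close to $1/12$. Heavy-Ball schemes tuned with $\kappa$ do better. As $\kappa\to0$ they reach $K=1/2$ in general \cite{ADLR} and $K=2-\sqrt2$ when the minimizer is unique \cite{ADR}. In the other direction, the only limit we know of comes from strongly convex functions, for which the optimal constant is $2$ \cite{VS,DT}. It was not known whether quadratic growth allows the same constant.

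A second question is whether randomness is of any use when the oracle is exact and the dimension is unrestricted. It is essential for nonsmooth nonconvex problems \cite{Kor}. For smooth convex problems, random coefficients have been used to recover accelerated rates with simpler iterations \cite{Even,AP,HZ}. The work closest to ours is that of Grimmer, Shu and Wang \cite{GSW}. They show that one coin flip improves the gradient-norm guarantee of the best \emph{fixed-step} method by a constant factor, and that random step-sizes beat every fixed schedule for gradient descent. Against \emph{adaptive} deterministic methods they obtain a separation for a single step, and they leave open what happens when the number of steps grows.

\medskip

This paper addresses both questions under quadratic growth. Let $e^{\rm det}_n(\kappa)$ and $e^{\rm ran}_n(\kappa)$ be the minimax relative errors of deterministic and randomized first-order methods after $n$ oracle calls. We prove that, for all small $\kappa$ and all $n$,
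\begin{equation}\label{eq:main}
\tfrac12\,e^{-0.834\sqrt\kappa\,n}\leqslant e^{\rm det}_n(\kappa)\leqslant C\,e^{-0.829\sqrt\kappa\,n},
\qquad
e^{\rm ran}_n(\kappa)\leqslant C\,e^{-0.835\sqrt\kappa\,n},
\end{equation}
with an absolute constant $C$. Hence the deterministic constant is determined to within one percent, and it is less than half of its strongly convex value. Moreover, it is exceeded by a method that stores two vectors and draws all its coefficients in advance. As in \cite{Free}, the knowledge of $L$ and $\mu$ can then be removed.

The gain from randomization is small, and its interest is theoretical. We do not determine either optimal constant exactly, and we have not optimized the threshold on $\kappa$. The guarantee of the parameter-free version is asymptotic.

\section{Preliminaries and notations}\label{sec:prelim}

We work in a real Hilbert space, of finite or infinite dimension. We write $F\in\mathcal H_L$ when $F=f+h$, where $f$ is convex with $L$-Lipschitz gradient, $h$ is proper, l.s.c.\ and convex, and the set $X^*$ of minimizers of $F$ is not empty. The minimal value is $F^*$ and $P$ is the projection onto $X^*$. We use the classical inequality (see, e.g., \cite{THG})
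\begin{equation}\label{eq:interp}
f(x')\geqslant f(x)+\ip{\nabla f(x)}{x'-x}+\frac1{2L}\|\nabla f(x')-\nabla f(x)\|^2 .
\end{equation}

\begin{definition}[Quadratic growth]
$F$ satisfies $\mathcal G^2_\mu$ if $F(x)-F^*\geqslant\frac\mu2\|x-P(x)\|^2$ for all $x$.
\end{definition}

\begin{definition}[First-order methods]
A deterministic method is given $L$, $\mu$, $h$, $F^*$ and a starting point $x_0\in\operatorname{dom}F$. It chooses each $x_n$ as an arbitrary function of these data and of $(f(x_i),\nabla f(x_i))_{i<n}$. A randomized method may also use a random seed, drawn independently of $F$.
\end{definition}

A point returned after $n$ oracle calls can be counted as $x_n$. The numbers in \eqref{eq:main} are
\[
\inf_{\text{methods}}\ \sup_{F,\,x_0}\ \frac{\E\,[F(x_n)-F^*]}{F(x_0)-F^*},
\]
where $F$ satisfies $\mathcal H_L$ and $\mathcal G^2_{\kappa L}$ in any dimension, and $x_0\notin X^*$. Below, $\kappa_0>0$ is a sufficiently small absolute constant. The constants $C$ and those hidden in $\bO(\cdot)$ are absolute unless stated otherwise.

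\section{Rewind-FISTA}\label{sec:rewind}

The method updates a pair $(y,z)$. If $x$ is the last point at which $\nabla f$ was evaluated, we set
\[
\Phi=f(x)+\ip{\nabla f(x)}{y-x}+\frac L2\|y-x\|^2+h(y)-F^*\ \geqslant\ F(y)-F^*.
\]
To a vector of weights $w=(\alpha,\beta,\delta)$ we attach the energy
\begin{equation}\label{eq:energy}
E_w=\alpha\,\Phi-\mu\beta\,\|y-P(y)\|^2+\mu\delta\,\|z-P(y)\|^2 .
\end{equation}
Energies with a negative quadratic term appear in \cite{ADR}, and the moving reference point $P(y)$ in \cite{ADLR}. The energy is linear in $w$. By $\mathcal G^2_\mu$ it is nonnegative on the cone $\{\alpha\geqslant\max(0,2\beta),\ \delta\geqslant0\}$. We write $w\succeq w'$ when $w-w'$ lies in this cone, so that $w\succeq w'$ implies $E_w\geqslant E_{w'}$.

\subsection{The momentum schedule}

The iterations are grouped into phases. During phase $j$ the weights $w_j(t)$ solve
\begin{equation}\label{eq:ode}
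\dot\alpha=\theta\alpha,\qquad\dot\beta=\dot\delta=2\theta\beta,\qquad\theta=2\sqrt{\delta/\alpha},
\end{equation}
starting from $w_j=(\alpha_j,\beta_j,\delta_j)$. In terms of $s=\alpha/\alpha_j$, the solution is
\[
\big(\alpha_js,\ \beta_js^2,\ \delta_j+\beta_j(s^2-1)\big).
\]
The phase stops at $s=s_j$, that is, at time
\begin{equation}\label{eq:duration}
t_j=\frac{\sqrt{\alpha_j}}2\int_1^{s_j}\frac{ds}{\sqrt{s\,(\delta_j+\beta_j(s^2-1))}} .
\end{equation}
The final weights are then compared with a combination $\sum_kp_{jk}w_k$ of initial weights. This combination and auxiliary numbers $u_j$ determine the law of the next phase. The data are given in Table~\ref{tab}.

\begin{table}[h]
\centering
\begin{tabular}{cllllc}
\toprule
$j$&$w_j$&$s_j$&$\sum_kp_{jk}w_k$&$u_j$&$\bar t_j$\\
\midrule
1&$(0.7,\ 0.0245,\ 1.0245)$&$2$&$w_2$&$0.7543$&$0.3375$\\
2&$(1.4,\ 0.098,\ 1.098)$&$2.6$&$0.8\,w_2+w_3$&$1$&$0.6351$\\
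3&$(2.52,\ 0.5841,\ 0.784)$&$1.13$&$0.55\,w_2+w_4$&$0.8999$&$0.1079$\\
4&$(2.0776,\ 0.692,\ 0.3418)$&$1.09$&$0.32\,w_1+w_5$&$0.4348$&$0.1001$\\
5&$(2.0405,\ 0.8143,\ 0.1441)$&$1.07$&$0.21\,w_1+w_6$&$0.2314$&$0.1106$\\
6&$(2.0363,\ 0.9272,\ 0.0469)$&$1.051$&$0.14\,w_1$&$0.0954$&$0.1211$\\
\midrule
0&$(1.25,\ 0.0625,\ 1.0625)$&$5.54$&$2.745\,w_0$&$1$&$1.2175$\\
\bottomrule
\end{tabular}
\caption{The randomized schedule (phases $1$ to $6$) and a deterministic periodic one (phase $0$).}
\label{tab}
\end{table}

\begin{lemma}\label{lem:table}
Let $U_j=\sum_kp_{jk}u_k$. For every phase $j$:
\begin{itemize}
\item[(i)] $\alpha>2\beta>0$ and $\delta>0$ on $[0,t_j]$;
\item[(ii)] $w_j(t_j)\succeq\sum_kp_{jk}w_k$;
\item[(iii)] $t_j\leqslant\bar t_j$ and $U_j\geqslant e^{\bar K\bar t_j}u_j$, where $\bar K=0.8352$ for $j\geqslant1$ and $\bar K=0.8292$ for $j=0$.
\end{itemize}
\end{lemma}

\subsection{Structure and convergence results}

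Rewind-FISTA is Algorithm~\ref{alg}. After each of the phases $2$ to $5$, a coin decides whether the method moves on to a phase with less friction or rewinds its schedule. The points $y$ and $z$ are never reset. Each iteration uses one gradient and one proximal step. The doubled step-size for $z$ is that of the optimized gradient method \cite{KF}. The proximal operator acts on $z$ with a long step, as in \cite{OptISTA,ProxITEM}.

\begin{algorithm}[h]
\caption{Rewind-FISTA}\label{alg}
\begin{algorithmic}
\Require $x_0\in\operatorname{dom}F$, $L>0$, $\kappa\in(0,\kappa_0]$
\State $\rho=0.9999$,\quad $\omega=\sqrt{\rho\kappa}$,\quad $y=z=\prox_{h/L}(x_0-\nabla f(x_0)/L)$,\quad $j=2$
\Loop
\For{$i=0,\dots,\lfloor t_j/\omega\rfloor-1$}
\State $(\alpha,\beta,\delta)=w_j(i\omega)$,\quad $\eta=2\omega\sqrt{\delta/\alpha}$,\quad $\xi=\eta\beta/\delta$,\quad $\zeta=2\rho/\eta$
\State $x=y+(\eta-\xi/\zeta)(z-y)$
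\State $z^+=\prox_{\zeta h/L}\big(z+\xi(y-z)-\zeta\nabla f(x)/L\big)$
\State $y^+=(1-\eta)y+\eta z+(z^+-z)/\zeta$
\State $(y,z)=(y^+,z^+)$
\EndFor
\State replace $j$ by $k$ with probability $p_{jk}u_k/U_j$
\EndLoop
\end{algorithmic}
\end{algorithm}

The weights grow along \eqref{eq:ode} while the energy stays almost constant. All proofs are in Appendix~\ref{sec:proofs}.

\begin{proposition}\label{prop:step}
Let $F$ satisfy $\mathcal H_L$ and $\mathcal G^2_\mu$ with $\kappa=\mu/L\leqslant\kappa_0$. Let $E$ be the energy before iteration $i$ of phase $j$, with weights $w_j(i\omega)$. Let $E^+$ be the energy after it, with weights $w_j((i+1)\omega)$. Then $E^+\leqslant(1+C\omega^2)E$.
\end{proposition}

\begin{theorem}\label{thm:upper}
Let $F$ be as above, and let $y_n$ be the value of $y$ after $n$ iterations of Algorithm~\ref{alg}. Then
\[
\E\,[F(y_n)-F^*]\leqslant C\,e^{-0.8351\sqrt\kappa\,n}\,(F(x_0)-F^*)\qquad\text{for all }n.
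\]
For any $p\in(0,1)$, with probability at least $1-p$, the errors $F(y_n)-F^*$ satisfy the same bound with $C/p$ in place of $C$, simultaneously for all $n$. If the algorithm is started with $j=0$, it is deterministic and the bound holds with $0.829$ in place of $0.8351$.
\end{theorem}

\subsection{A parameter-free version}

For a point $r$, let $r^+=\prox_{h/L^+}(r-\nabla f(r)/L^+)$ be the Forward-Backward step with backtracking \cite[Algorithm~2]{Free}. Here $L^+$ is the first of $1,2,4,\dots$ for which
\[
f(r^+)\leqslant f(r)+\ip{\nabla f(r)}{r^+-r}+\tfrac{L^+}2\|r^+-r\|^2 .
\]
The quantity $\psi(r)=\|L^+(r-r^+)\|^2$ is observable.

The parameter-free method keeps a current point $r$ and outputs $r^+$. A \emph{trial} of length $k$ with guesses $(\hat L,\hat\kappa)$ runs Algorithm~\ref{alg} from $r^+$ for $k$ iterations. Its result $r'$ is accepted, and replaces $r$, if
\[
\psi(r')\leqslant e^{-0.835\sqrt{\hat\kappa}\,k}\,\psi(r).
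\]
In epoch $k=1,2,\dots$ we list the pairs $(\hat L,\hat\kappa)\in(\frac1k\mathbb N^*)^2$ with $\hat L\leqslant k$ and $\hat\kappa\leqslant\kappa_0$, in order of decreasing $\hat\kappa$. Trials of length $k$ are repeated with one pair until a rejection, and then the next pair is used. The epoch ends after $k^4$ acceptances, or when the list is exhausted.

\begin{corollary}\label{cor:free}
Let $F$ satisfy $\mathcal H_L$ and $\mathcal G^2_\mu$ with unknown $L$ and $\mu$, and let $\hat x_n$ be the output of this method after $n$ oracle calls. Almost surely,
\[
\limsup_{n\to\infty}\frac1n\ln\big(F(\hat x_n)-F^*\big)\leqslant-0.835\sqrt{\min(\mu/L,\kappa_0)} .
\]
\end{corollary}

\section{A lower bound for deterministic methods}\label{sec:lower}

\begin{theorem}\label{thm:lower}
Let $L>0$, $\kappa\leqslant\kappa_0$ and $N\in\mathbb N$. For every deterministic method on $\R^{2N+2}$ there is a convex function $f$ with $L$-Lipschitz gradient, a unique minimizer and $f^*=0$, which satisfies $\mathcal G^2_{\kappa L}$ and is such that
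\[
f(x_n)-f^*\geqslant\tfrac12\,e^{-0.834\sqrt\kappa\,n}\,(f(x_0)-f^*)>0\qquad\text{for all }n\leqslant N .
\]
In infinite dimension there is one such function for which this holds for all $n$.
\end{theorem}

Theorems~\ref{thm:upper} and~\ref{thm:lower} give \eqref{eq:main}, and therefore the following.

\begin{corollary}\label{cor:sep}
For $\kappa\leqslant\kappa_0$ and all $n$,
\[
e^{\rm det}_n(\kappa)\geqslant C^{-1}e^{\sqrt\kappa\,n/1000}\,e_n^{\rm ran}(\kappa).
\]
The same is true if the class is restricted to smooth functions with a unique minimizer.
\end{corollary}

The second part of Theorem~\ref{thm:lower} also shows that no deterministic method has the property stated in Corollary~\ref{cor:free}, even if it knows $L$ and $\mu$.

The proof uses a resisting oracle \cite{NY}, with answers interpolated by a Moreau envelope. Unlike the oracles of \cite{Drori,DT}, it adapts the size of its answers to the queries, and not only their directions. It keeps a provisional minimizer and a budget $R$ for the squared distance by which this minimizer may still move. At each query it spends a part $b$ of the budget and discards a part $\Delta$. To each answer it attaches a value $v$ and a bound $W$ on the squared distance to the final minimizer. In suitable units, quadratic growth reads $2v\geqslant W$.

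For $\ell\in[0,1]$ let
\[
V_\ell=1-\frac\ell8+\frac{\ell^2}{16},\qquad W_\ell=2-\frac{5\ell}{16},\qquad R_\ell=1.347+\frac\ell{10},\qquad\sigma_\ell=2V_\ell-W_\ell=\frac\ell{16}+\frac{\ell^2}8 .
\]
The function $V_\ell$ decreases, $R_\ell$ and $\sigma_\ell$ increase, and all three are convex. The following sets are therefore closed and convex:
\begin{align*}
\mathcal K&=\{(v,W,R):\ v\geqslant V_\ell,\ 2v-W\geqslant\sigma_\ell,\ R\geqslant R_\ell\ \text{ for some }\ell\in[0,1]\},\\
\mathcal C&=\{(v,W,v',R):\ (v,W,R)\in\mathcal K,\ \text{ and }v'\geqslant V_{\ell'},\ R\geqslant R_{\ell'}\text{ for some }\ell'\in[0,1]\}.
\end{align*}
The oracle keeps all its answers in a slowly shrinking multiple of $\mathcal K$. This rests on two lemmas.

\begin{lemma}\label{lem:scalar}
There is $c_0\in[0.8,0.834)$ with the following property. Let $\alpha>0$ and $0\leqslant\beta\leqslant\min(\alpha/2,\delta)$, and let $\ell$ minimize $\alpha V_\ell-\beta W_\ell+\delta R_\ell$ on $[0,1]$. Then
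\[
2\sqrt{\delta/\alpha}\,\big(\alpha V_\ell-2\beta(W_\ell-R_\ell)\big)\leqslant c_0\,(\alpha V_\ell-\beta W_\ell+\delta R_\ell).
\]
\end{lemma}

\begin{lemma}\label{lem:viable}
Let $\nu>0$ be small and $\varepsilon=c_0\sqrt\nu\,(1-20\sqrt\nu)^{-3/2}$. For every $(v,W,v',R)\in\mathcal C$ and $\eta\in[0,1]$ there are $b,\Delta\geqslant0$ such that
\begin{equation}\label{eq:next}
\Big((1-\eta)v+\frac{\eta^2b}{4\nu},\ \ R+(1-\eta)^2(W-R)-\Delta,\ \ v',\ \ R-b-\Delta\Big)\in(1-\varepsilon)\,\mathcal C .
\end{equation}
\end{lemma}

\begin{remark}
The condition $\beta\leqslant\delta$ in Lemma~\ref{lem:scalar} explains the separation. It comes from the move $\Delta$: against a deterministic method, the oracle may decide afterwards that the minimizer was closer than its budget allowed. Phases $4$ to $6$ of Table~\ref{tab} have $\beta>\delta$, and they are entered at random, after the function has been fixed. Splitting one energy into terms that recombine in expectation is also the mechanism of \cite{GSW}.
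\end{remark}

\appendix
\section{Proofs of the main results}\label{sec:proofs}

Dividing $F$ by $L$, we assume that $L=1$ and $\mu=\kappa$, except in Section~\ref{sec:pf-free}.

\subsection{Proof of Lemma~\ref{lem:table}}

(i) The function $\alpha-2\beta=\alpha_js-2\beta_js^2$ is concave in $s$ and positive at $s=1$ and $s=s_j$. The weights $\beta$ and $\delta$ increase.

(ii) The difference $w_j(t_j)-\sum_kp_{jk}w_k$ vanishes for $j=1$. Its other values are
\begin{align*}
j=2&:\ 10^{-5}(0,\ -2,\ 8),&j=3&:\ 10^{-5}(0,\ -6.271,\ 3.729),\\
j=4&:\ 10^{-5}(8.4,\ 2.52,\ 2.52),&j=5&:\ 10^{-5}(3.5,\ -5.293,\ 4.707),\\
j=6&:\ (2.0421513,\ 1.020756\ldots,\ 0.000456\ldots),&j=0&:\ (3.49375,\ 1.7466625,\ 0.0016625).
\end{align*}
All of them lie in the cone.

(iii) Let $\gamma=\delta_j-\beta_j$. The logarithm of the integrand in \eqref{eq:duration} has second derivative
\[
\frac1{2s^2}\Big(1-\frac{2\beta_js^2(\gamma-\beta_js^2)}{(\gamma+\beta_js^2)^2}\Big)>0 .
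\]
So the integrand is convex and the trapezoidal rule overestimates $t_j$. With $100$ equal subintervals it gives values below $\bar t_j$. For reference,
\[
(t_0,\dots,t_6)\approx(1.21695,\ 0.33744,\ 0.63498,\ 0.10784,\ 0.09999,\ 0.11053,\ 0.12102).
\]
Finally, for $j=0,\dots,6$ the numbers $e^{-\bar K\bar t_j}U_j$ exceed, respectively,
\[
1.0002,\quad 0.75436,\quad 1.0001,\quad 0.89993,\quad 0.43485,\quad 0.231405,\quad 0.09544,
\]
and hence exceed $u_j$.

\subsection{Proof of Proposition~\ref{prop:step}}

Let $x^*\in X^*$. The function $F-F^*$ is the sum of
\[
f-f(x^*)-\ip{\nabla f(x^*)}{\cdot-x^*}\qquad\text{and}\qquad h-h(x^*)+\ip{\nabla f(x^*)}{\cdot-x^*}.
\]
Both terms are nonnegative, so both vanish on $X^*$. Replacing $f$ and $h$ by them changes neither the iterates nor $\Phi$. We may thus assume that $f$, $\nabla f$ and $h$ vanish on $X^*$.

By Lemma~\ref{lem:table}(i), the quantities $\alpha$, $\beta$, $\delta$ and $\alpha-2\beta$ lie between two positive absolute constants. Therefore $\eta$, $\xi$ and $1/\zeta$ are of order $\omega$, and
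\begin{equation}\label{eq:control}
\Phi+\kappa\|y-P(y)\|^2+\kappa\|z-P(y)\|^2=\bO(E).
\end{equation}

Put $u=y-z$, $g=\nabla f(x)$ and $\eta'=\eta-\xi/\zeta=\eta+\bO(\omega^2)$. There is $s\in\partial h(z^+)$ such that, with $G=g+s$,
\[
z^+=z+\xi u-\zeta G,\qquad y^+=x-G=y-\eta'u-G .
\]
Let $x^-$, $g^-$, $s^-$ be the same objects at the previous iteration, or at the initialization. Then $s^-\in\partial h(z)$ and $y=x^--g^--s^-$. With $A=f(x)-\frac12\|g\|^2$ and $A^-=f(x^-)-\frac12\|g^-\|^2$, we have
\[
\Phi^+=A+\tfrac12\|s\|^2+h(y^+),\qquad\Phi=A^-+\tfrac12\|s^-\|^2+h(y).
\]
From now on $x^*=P(y^+)$, $X=y-x^*$ and $Z=z-x^*$, so that $u=X-Z$.

\paragraph{Step 1: function values.}
Let $d=(z^+-z)/\zeta=(\xi/\zeta)u-G$, so that $y^+=(1-\eta)y+\eta z+d$. Inequality \eqref{eq:interp}, with $x'=x^-$ and with $x'=x^*$, gives
\[
A\leqslant A^-+\ip g{y^++s-y-s^-},\qquad A\leqslant\ip g{y^++s-x^*}.
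\]
We combine these with weights $1-\eta$ and $\eta$:
\[
A\leqslant(1-\eta)A^-+\ip g{\eta Z+d+s-(1-\eta)s^-}.
\]
Since $\eta\zeta=2\rho>1$, the point $y^+=(1-\eta)y+(\eta-1/\zeta)z+z^+/\zeta$ is a convex combination. Moreover $h(z)\leqslant h(z^+)-\zeta\ip{s^-}d$ and $h(z^+)\leqslant\ip s{Z+\zeta d}$. Hence
\[
h(y^+)\leqslant(1-\eta)h(y)+\eta\ip sZ+2\rho\ip sd-(2\rho-1)\ip{s^-}d .
\]
Add the last two displays, substitute $g=G-s$, and set $S=s-s^-$. This gives
\[
\Phi^+\leqslant(1-\eta)\Phi+\eta\ip GZ+\ip{G+(2\rho-1)S}d+\ip GS+\eta\ip G{s^-}-\frac{1-\eta}2\|S\|^2-\frac\eta2\|s\|^2 .
\]
Now $\eta\ip G{s^-}-\frac\eta2\|s\|^2\leqslant\frac\eta2\|G\|^2-\eta\ip GS$, so
\[
\Phi^+\leqslant(1-\eta)\Phi+\eta\ip GZ-\Big(1-\frac\eta2\Big)\|G\|^2+(2-2\rho-\eta)\ip GS-\frac{1-\eta}2\|S\|^2+\frac\xi\zeta\ip u{G+(2\rho-1)S}.
\]
We maximize over $S$ and apply Young's inequality. Since $\xi/\zeta=\bO(\omega^2)$ and $4(1-\rho)^2<(1-\rho)/4$, we obtain for small $\omega$
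\begin{equation}\label{eq:phi}
\Phi^+\leqslant(1-\eta)\Phi+\eta\ip GZ-\frac{1+\rho}2\|G\|^2+\bO(\omega^4)\|u\|^2 .
\end{equation}

\paragraph{Step 2: distances.}
By \eqref{eq:ode}, the new weights equal $(\alpha+\eta\alpha,\ \beta+2\eta\beta,\ \delta+2\eta\beta)$ up to $\bO(\omega^2)$. The parameters satisfy $\delta\xi=\eta\beta$, $2\kappa\delta\zeta=\alpha\eta$ and $\kappa\delta\zeta^2=\rho\alpha$. Let $\mathcal R$ stand for any term of the form
\[
\bO(\omega^2)\Phi+\bO(\omega^4)(\|X\|^2+\|Z\|^2)+\bO(\omega^2)(\|X\|+\|Z\|)\|G\|+\bO(\omega)\|G\|^2 .
\]
Using \eqref{eq:phi} and expanding $\|X-\eta'u-G\|^2$ and $\|Z+\xi u-\zeta G\|^2$, we find
\begin{align*}
\alpha^+\Phi^+&\leqslant\alpha\Phi+\alpha\eta\ip GZ-\tfrac{1+\rho}2\alpha\|G\|^2+\mathcal R,\\
-\kappa\beta^+\|y^+-x^*\|^2&\leqslant-\kappa\beta\|X\|^2-2\kappa\eta\beta\ip XZ+\mathcal R,\\
\kappa\delta^+\|z^+-x^*\|^2&=\kappa\delta\|Z\|^2+2\kappa\eta\beta\ip XZ-\alpha\eta\ip GZ+\rho\alpha\|G\|^2+\mathcal R .
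\end{align*}
The cross terms cancel in the sum:
\begin{equation}\label{eq:sum}
E^+\leqslant\alpha\Phi-\kappa\beta\|X\|^2+\kappa\delta\|Z\|^2-\frac{1-\rho}2\,\alpha\|G\|^2+\mathcal R .
\end{equation}

\paragraph{Step 3: change of projection.}
Clearly $\|X\|\geqslant\|y-P(y)\|$. Let $D=x^*-P(y)$. The projection inequalities read $\ip{y^+-x^*}D\geqslant0$ and $\ip{y-P(y)}D\leqslant0$. Since
\[
\eta'(z-P(y))=(y^+-x^*)-(1-\eta')(y-P(y))+D+G,
\]
they give $\eta'\ip{z-P(y)}D\geqslant\|D\|^2+\ip GD$. Hence
\[
\|Z\|^2\leqslant\|z-P(y)\|^2-\frac{\|D\|^2+2\ip GD}{\eta'}\leqslant\|z-P(y)\|^2+\frac{\|G\|^2}{\eta'} .
\]
The first three terms of \eqref{eq:sum} thus add up to at most $E+\bO(\omega)\|G\|^2$. By \eqref{eq:control} and $X=Z+u$, we also have $\kappa(\|X\|^2+\|Z\|^2)=\bO(E+\omega\|G\|^2)$. Young's inequality now bounds all the error terms by $\frac{1-\rho}2\alpha\|G\|^2+\bO(\omega^2)E$ for small $\omega$. This proves the proposition.

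\subsection{Proof of Theorem~\ref{thm:upper}}

Phase $j$ has $n_j=\lfloor t_j/\omega\rfloor$ iterations. By Proposition~\ref{prop:step}, they multiply the energy by at most $1+\bO(\omega)$. By \eqref{eq:control}, so does the replacement of $w_j(n_j\omega)$ by $w_j(t_j)$.

Let $k$ be the next phase. The pair $(y,z)$ at the end of phase $j$ does not depend on $k$. By linearity and Lemma~\ref{lem:table},
\[
\E_k\Big[\frac{E_{w_k}}{u_k}\Big]=\frac1{U_j}\sum_kp_{jk}E_{w_k}\leqslant\frac{E_{w_j(t_j)}}{U_j}\leqslant(1+\bO(\omega))\,e^{-\bar Kt_j}\,\frac{E^{\rm start}}{u_j},
\]
where $E^{\rm start}$ is the energy at the start of phase $j$. Put $K=0.8351$, or $K=0.829$ for $j=0$. Then $K<\bar K\sqrt\rho$ and $\sqrt\kappa\,n_j\leqslant t_j/\sqrt\rho$. So for $\kappa\leqslant\kappa_0$,
\[
(1+\bO(\omega))\,e^{-\bar Kt_j}\leqslant e^{-K\sqrt\kappa\,n_j}.
\]

Suppose that the $r$-th phase of the run has type $j_r$ and starts at iteration $N_r$ with energy $E_r$. We have shown that $M_r=e^{K\sqrt\kappa\,N_r}E_r/u_{j_r}$ is a nonnegative supermartingale. Initially $z=y$, and $y$ minimizes the expression that defines $\Phi$. So $\Phi\leqslant F(x_0)-F^*$ and $M_0\leqslant C(F(x_0)-F^*)$.

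Let $r(n)$ be the index of the phase containing iteration $n$. It is a bounded stopping time, because the length of a phase is known at its start. By Proposition~\ref{prop:step} and \eqref{eq:control},
\[
F(y_n)-F^*\leqslant C\,e^{-K\sqrt\kappa\,n}M_{r(n)} .
\]
Optional stopping gives the bound in expectation. The maximal inequality $\mathbb P(\sup_rM_r>M_0/p)\leqslant p$ gives the bound in probability.

\subsection{Proof of Corollary~\ref{cor:free}}\label{sec:pf-free}

Here constants may depend on $L$ and $\mu$. We have $1\leqslant L^+\leqslant\max(1,2L)$, so computing $r^+$ takes a bounded number of calls. The descent property of the step gives $\psi(r)\leqslant2L^+(F(r)-F^*)$. The vector $L^+(r-r^+)+\nabla f(r^+)-\nabla f(r)$ belongs to $\partial F(r^+)$. Convexity and $\mathcal G_\mu^2$ then give, as in \cite{Free},
\[
F(r^+)-F^*\leqslant\frac{2(1+L)^2}\mu\,\psi(r).
\]

Let $\kappa_*=\min(\mu/L,\kappa_0)$. For large $k$, the list of epoch $k$ contains a pair with $\hat L_k\geqslant L$, $\hat\kappa_k\hat L_k\leqslant\mu$ and $\hat\kappa_k\to\kappa_*$. Theorem~\ref{thm:upper} applies to this pair. By Markov's inequality, each of its trials is rejected with conditional probability at most $C\exp(-10^{-4}\sqrt{\hat\kappa_k}\,k)$. There are at most $k^4$ such trials. By the Borel--Cantelli lemma, almost surely this pair is rejected in finitely many epochs only.

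Every later epoch contains $k^4$ accepted trials, all with $\hat\kappa\geqslant\hat\kappa_k$, and at most $k^3$ rejected ones. It uses $(1+o(1))k^5$ calls and multiplies $\psi(r)$ by at most $\exp(-(0.835\sqrt{\kappa_*}-o(1))k^5)$. Since $\psi(r)$ never increases and $k^5=o(\sum_{i<k}i^5)$, the claim follows.

\subsection{Proof of Lemma~\ref{lem:scalar}}

By homogeneity we take $(\alpha,\beta,\delta)=(1,k,q^2)$ with $q\geqslant0$ and $0\leqslant k\leqslant\min(q^2,1/2)$. The minimizer is
\[
\ell=\max(0,\ 1-0.8q^2-2.5k).
\]
The ratio of the two sides of the inequality is continuous and tends to $0$ as $q\to\infty$. It is therefore enough to show that
\begin{align*}
Q&:=0.834\,(V_\ell-kW_\ell+q^2R_\ell)-2q\big(V_\ell-2k(W_\ell-R_\ell)\big)\\
&\phantom{:}=0.834-2q+1.123398q^2+k(2.612q-1.668)-0.052125\ell^2+q\ell\,(0.25-0.125\ell-1.65k)
\end{align*}
is positive.

\paragraph{The region $0.8q^2+2.5k\leqslant1$.}
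Eliminating $k$ gives $Q=A_0+A_1\ell+A_2\ell^2$ for $\max(0,1-3.3q^2)\leqslant\ell\leqslant1-0.8q^2$, where
\begin{gather*}
A_0=0.1668-0.9552q+1.657158q^2-0.83584q^3,\\
A_1=0.6672-1.4548q+0.528q^3,\qquad A_2=0.535q-0.052125 .
\end{gather*}
Note that $A_2>0$ for $q\geqslant0.1$.

(a) Let $q\leqslant0.52$. If $q\leqslant0.1$, then $\partial_\ell Q>0.5-0.11>0$. Otherwise $\partial_\ell Q$ is at least its value at $\ell=1-3.3q^2$, namely
\[
0.56295-0.3848q+0.344025q^2-3.003q^3 .
\]
This decreases in $q$ and exceeds $0.03$ at $q=0.52$. So $Q$ is smallest at $\ell=1-3.3q^2$, where it equals
\[
0.781875-1.875q-0.200577q^2+0.962q^3-0.56764125q^4+4.08375q^5 .
\]
On $[0,0.52]$ the derivative of this polynomial is at most $-1.875-0.4q+7.23q^2<0$. Its value at $0.52$ exceeds $0.0016$.

(b) Let $q=0.73+t$ with $-0.21\leqslant t\leqslant0.22$. We have
\begin{align*}
4A_0A_2-A_1^2={}&-0.47993364+2.49739632q-4.506088483q^2\\
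&+3.01602756q^3-0.2524288q^4-0.278784q^6 .
\end{align*}
This equals $a_0+a_1t+t^2T(t)$ with $a_0>0.00128$, $0<a_1<0.00068$ and, to five decimals,
\[
T(t)=0.10435+0.10990t-2.48089t^2-1.22107t^3-0.27878t^4 .
\]
The function $T$ is concave on the interval and exceeds $-0.018$ at both ends. Thus $4A_0A_2-A_1^2>0.00128-0.00015-0.00088>0$, and $Q>0$.

(c) Let $q=1+t$ with $0.95\leqslant q\leqslant\sqrt{1.25}$, so that $-0.05\leqslant t\leqslant0.12$. Then $\partial_\ell Q$ is at most its value at $\ell=1-0.8q^2$, namely
\[
0.56295-0.3848q+0.0834q^2-0.328q^3<0 .
\]
So $Q$ is smallest at $k=0$, where it equals
\[
0.000313+0.005156t+t^2(0.206638-0.93344t-0.43336t^2-0.08t^3).
\]
The bracket is positive and $0.000313-0.05\cdot0.005156>0$.

\paragraph{The region $0.8q^2+2.5k\geqslant1$.}
Here $\ell=0$ and $Q$ is affine in $k$, so we only check the extreme values of $k$. The line $0.8q^2+2.5k=1$ was treated above. Three cases remain.
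\begin{itemize}
\item If $k=0$ and $q^2\geqslant1.25$, then $Q=0.834-2q+1.123398q^2$. This increases in $q$ and is positive at $q^2=1.25$ by (c).
\item If $k=1/2$, then $q>0.7$ and $Q=1.123398q^2-0.694q>0$.
\item If $k=q^2$, then $t=q-0.58\geqslant-0.03$ and
\[
Q=0.0004284312+0.00429208t+t^2(4.000278+2.612t)>0 .
\]
\end{itemize}

\subsection{Proof of Lemma~\ref{lem:viable}}

The set $\mathcal C$ is the sum of two sets. The first is the compact set of \emph{corners} $(V_\ell,W_\ell,V_{\ell'},R_{\ell'})$, $0\leqslant\ell\leqslant\ell'\leqslant1$. The second is the cone generated by $(1,2,0,0)$, $(0,-1,0,0)$, $(0,0,1,0)$ and $(0,0,0,1)$. Indeed, a label $\ell'<\ell$ can be replaced by $\ell$. At a corner, $V_\ell\leqslant1$ and $0<W_\ell-R_{\ell'}<V_\ell$. We consider linear forms
\[
\Psi(v,W,v',R)=\alpha v-\beta W+\alpha'v'+\delta R,\qquad0\leqslant\beta\leqslant\min(\alpha/2,\delta),\quad\alpha'\geqslant0 .
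\]
Such a form attains its minimum on $\mathcal C$ at a corner, and $\min_{\mathcal C}\Psi\geqslant1.347\,\delta$.

\paragraph{Step 1.}
We claim that, if $\alpha>0$, some minimizing corner satisfies
\begin{equation}\label{eq:claim}
2\sqrt{\delta/\alpha}\,\big(\alpha V_\ell-2\beta(W_\ell-R_{\ell'})\big)\leqslant c_0\min_{\mathcal C}\Psi .
\end{equation}
We may assume $\delta>0$. For a fixed corner, the left-hand side increases with $\alpha$. At a corner $\Psi=\varphi_1(\ell)+\varphi_2(\ell')$, where $\varphi_1(\ell)=\alpha V_\ell-\beta W_\ell$ and $\varphi_2(\ell')=\alpha'V_{\ell'}+\delta R_{\ell'}$ are convex. Let $\ell_1$ and $\ell_2<1$ be their minimizers on $[0,1]$.

If $\ell_1\geqslant\ell_2$, then by convexity some minimizing corner has $\ell=\ell'$. Lemma~\ref{lem:scalar} for the weights $(\alpha+\alpha',\beta,\delta)$ gives \eqref{eq:claim}.

If $\ell_1<\ell_2$, the minimizing corner has $(\ell,\ell')=(\ell_1,\ell_2)$, and $\alpha'=0.8\delta/(1-\ell_2)$. Hence
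\[
\min_{\mathcal C}\Psi=\varphi_1(\ell_1)+\delta\,\Gamma(\ell_2),\qquad\text{where}\quad\Gamma(\ell)=R_\ell+\frac{0.8V_\ell}{1-\ell} .
\]
With $\alpha''=0.8\delta/(1-\ell_1)$, the function $\alpha''V_\ell+\delta R_\ell$ is minimal at $\ell_1$. Lemma~\ref{lem:scalar} for the weights $(\alpha+\alpha'',\beta,\delta)$ therefore gives
\[
2\sqrt{\delta/\alpha}\,\big(\alpha V_{\ell_1}-2\beta(W_{\ell_1}-R_{\ell_1})\big)\leqslant c_0\big(\varphi_1(\ell_1)+\delta\,\Gamma(\ell_1)\big).
\]
Now replace $R_{\ell_1}$ by $R_{\ell_2}$ on the left and $\Gamma(\ell_1)$ by $\Gamma(\ell_2)$ on the right. Since $\beta^2\leqslant\alpha\delta/2$, the left-hand side grows by at most $\frac{2\sqrt2}{10}\delta(\ell_2-\ell_1)$. Since $\Gamma'(\ell)=0.8V_\ell/(1-\ell)^2\geqslant0.8$, the right-hand side grows by at least $0.64\,\delta(\ell_2-\ell_1)$. This proves \eqref{eq:claim}.

\paragraph{Step 2.}
Suppose that \eqref{eq:next} fails for all $b,\Delta\geqslant0$. The points in \eqref{eq:next} form a translated polyhedral cone, and the convex set $\mathcal C$ is the sum of a compact set and a polyhedral cone. So the two sets can be strictly separated. There is a linear form $\Psi$ whose values at all these points are smaller than $(1-\varepsilon)\min_{\mathcal C}\Psi$.

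Since $\Psi$ is bounded below on $\mathcal C$, we have $0\leqslant\beta\leqslant\alpha/2$, $\alpha'\geqslant0$ and $\delta\geqslant0$. Letting $\Delta\to\infty$ and $b\to\infty$ gives
\[
\beta\leqslant\delta,\qquad\alpha\eta^2\leqslant4\nu\delta .
\]
For $b=\Delta=0$, the value of $\Psi$ is $\tilde\Psi(v,W,v',R)$, where $\tilde\Psi$ has the coefficients
\[
\tilde\alpha=(1-\eta)\alpha,\qquad\tilde\beta=(1-\eta)^2\beta,\qquad\tilde\alpha'=\alpha',\qquad\tilde\delta=\delta-\beta+\tilde\beta .
\]
These satisfy $0\leqslant\tilde\beta\leqslant\min(\tilde\alpha/2,\tilde\delta)$. With $m=\min_{\mathcal C}\tilde\Psi\geqslant0$, we have obtained $m<(1-\varepsilon)\min_{\mathcal C}\Psi$. To reach a contradiction, it suffices to find a corner minimizing $\tilde\Psi$ at which
\[
\Psi-\tilde\Psi=\eta\alpha V_\ell-(2\eta-\eta^2)\beta\,(W_\ell-R_{\ell'})\leqslant\varepsilon m .
\]

If $\alpha\leqslant\delta/100$, then $\Psi-\tilde\Psi\leqslant\eta\alpha\leqslant2\sqrt{\nu\alpha\delta}\leqslant\sqrt\nu\,\delta/5$. Also $m\geqslant1.347(\delta-\beta)\geqslant\delta$, so any minimizing corner will do.

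If $\alpha>\delta/100$, then $\eta<20\sqrt\nu$. As $\tilde\delta\geqslant(1-\eta)^2\delta$, we have
\[
\frac\eta{1-\eta}\leqslant2\sqrt{\nu\tilde\delta/\tilde\alpha}\;(1-\eta)^{-3/2}.
\]
At the corner given by Step~1 for $\tilde\Psi$,
\[
\Psi-\tilde\Psi\leqslant\frac\eta{1-\eta}\big(\tilde\alpha V_\ell-2\tilde\beta(W_\ell-R_{\ell'})\big)\leqslant c_0\sqrt\nu\,(1-\eta)^{-3/2}\,m\leqslant\varepsilon m .
\]
This is the required contradiction.

\subsection{Proof of Theorem~\ref{thm:lower}}

Let $x_0=0$, $h=0$ and $\nu=\kappa/(1-\kappa)$, and let $\varepsilon$ be as in Lemma~\ref{lem:viable}. Since $c_0<0.834$, we have $1-\varepsilon\geqslant e^{-0.834\sqrt\kappa}$ for $\kappa\leqslant\kappa_0$.

\paragraph{The invariant.}
The oracle answers the query $x_j$ with a gradient $g_j$ and a value $v_j+\frac12\|g_j\|^2$. We put
\[
y_j=x_j-g_j,\qquad m_j(y)=v_j+\ip{g_j}{y-y_j}\qquad(j\geqslant0),
\]
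and we add an initial point $y_{-1}=0$ with $v_{-1}=1$. After $n$ answers, the oracle holds a subspace $\mathcal V$ of dimension at most $2n$ that contains all the $x_j$ and $g_j$, a point $p\in\mathcal V$ and a number $R$. With $\Lambda=(1-\varepsilon)^n$ and $W^i=\nu\|y_i-p\|^2+R$, it maintains
\begin{itemize}
\item[(I)] $m_j(y_i)\leqslant v_i$ and $m_j(p)\leqslant0$ for $0\leqslant j<n$ and $-1\leqslant i<n$;
\item[(II)] $(v_i,W^i,R)\in\Lambda\mathcal K$ for $-1\leqslant i<n$.
\end{itemize}
For $n=0$ these hold with $p=0$ and $R=1.347$.

\paragraph{Answering a query.}
Given the query $x=x_n$, add it to $\mathcal V$ and choose a unit vector $e\perp\mathcal V$. For weights $\lambda=(\lambda_i)_{-1\leqslant i<n}$ with $\lambda_i\geqslant0$ and $\eta:=1-\sum_i\lambda_i\geqslant0$, let $y_\lambda=\sum_i\lambda_iy_i+\eta p$.

For $b\geqslant0$, let $\mathcal A(b)$ be the set of weights that minimize the convex function
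\begin{equation}\label{eq:prox}
\sum_i\lambda_iv_i+\frac{\eta^2b}{4\nu}+\frac12\|x-y_\lambda\|^2 .
\end{equation}
For given weights, let $\mathcal B(\lambda)$ be the set of pairs $b,\Delta\geqslant0$ such that
\begin{equation}\label{eq:B}
\Big(\sum_i\lambda_iv_i+\frac{\eta^2b}{4\nu},\ \ R+(1-\eta)\sum_i\lambda_i(W^i-R)-\Delta,\ \ \min_iv_i,\ \ R-b-\Delta\Big)\in(1-\varepsilon)\Lambda\,\mathcal C .
\end{equation}
Let $(v,W)$ be the average of the pairs $(v_i,W^i)$ with weights $\lambda_i/(1-\eta)$, or any one of these pairs if $\eta=1$. By (II) and convexity, $(v,W,\min_iv_i,R)\in\Lambda\mathcal C$. So $\mathcal B(\lambda)$ is not empty, by Lemma~\ref{lem:viable} and homogeneity. It is convex and contained in $[0,R]^2$.

Both correspondences have closed graphs and nonempty convex values. By Kakutani's fixed point theorem, there are $\lambda\in\mathcal A(b)$ and $(b,\Delta)\in\mathcal B(\lambda)$. With $a=\sqrt{b/\nu}$ and $\gamma=\eta a/2$, define
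\[
g_n=x-y_\lambda+\gamma e,\qquad v_n=\sum_i\lambda_iv_i+\gamma^2,\qquad p^+=p-ae,\qquad R^+=R-b-\Delta .
\]
Then $y_n=y_\lambda-\gamma e$. Finally, add $e$ to $\mathcal V$.

\paragraph{Verification of (I).}
Regard \eqref{eq:prox} as a function on the simplex of the $(\lambda,\eta)$. At a minimizer, each partial derivative is at least the weighted average of all of them. This reads
\[
v_i\geqslant v_n+\gamma^2+\ip{x-y_\lambda}{y_i-y_\lambda}\quad(i<n),\qquad\gamma a\geqslant v_n+\gamma^2+\ip{x-y_\lambda}{p-y_\lambda}.
\]
These inequalities say exactly that $m_n(y_i)\leqslant v_i$ and $m_n(p^+)\leqslant0$. For $j<n$ we have $g_j\perp e$. Hence
\[
m_j(p^+)=m_j(p)\leqslant0,\qquad m_j(y_n)=m_j(y_\lambda)\leqslant\sum_i\lambda_iv_i\leqslant v_n .
\]

\paragraph{Verification of (II).}
Let $\Lambda^+=(1-\varepsilon)\Lambda$. By Jensen's inequality,
\[
\nu\|y_n-p^+\|^2+R^+=\nu\Big\|\sum_i\lambda_i(y_i-p)\Big\|^2+b\Big(1-\frac\eta2\Big)^2+R^+\leqslant R+(1-\eta)\sum_i\lambda_i(W^i-R)-\Delta .
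\]
So \eqref{eq:B} gives (II) for $i=n$.

For $i<n$, the new value of $W^i$ is $W^i-\Delta$. By the former (II), there is $\ell$ with $v_i\geqslant\Lambda V_\ell$ and $2v_i-W^i\geqslant\Lambda\sigma_\ell$. By \eqref{eq:B}, there is $\ell'$ with $v_i\geqslant\Lambda^+V_{\ell'}$ and $R^+\geqslant\Lambda^+R_{\ell'}$. Since $\sigma_\ell$ and $R_\ell$ are nonnegative and increasing, the label $\min(\ell,\ell')$ shows that $(v_i,W^i-\Delta,R^+)\in\Lambda^+\mathcal K$.

\paragraph{The function.}
Let $x^*$ be the point $p$ after the queries $x_0,\dots,x_N$. In infinite dimension we continue forever and let $x^*$ be the limit of the points $p$. This limit exists, because the increments are orthogonal and the sum of all the $b$ is at most $1.347$. By (I) and (II), for all $i$ and $j$,
\[
m_j(y_i)\leqslant v_i,\qquad m_j(x^*)\leqslant0,\qquad\frac\nu2\|y_i-x^*\|^2\leqslant v_i .
\]
Let $H$ be the largest l.s.c.\ convex function with $H(x^*)\leqslant0$ and $H(y_i)\leqslant v_i$ for all $i$. Then $H\geqslant m_j$ for all $j$, and $H\geqslant\frac\nu2\|\cdot-x^*\|^2$. In particular $H(y_j)=v_j$ and $g_j\in\partial H(y_j)$ for $j\geqslant0$. Define
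\[
f(x)=\min_y\ H(y)+\tfrac12\|x-y\|^2 .
\]
This function is convex with $1$-Lipschitz gradient. It satisfies $f(x^*)=0$ and
\[
f(x)\geqslant\frac\nu{2(1+\nu)}\|x-x^*\|^2=\frac\kappa2\|x-x^*\|^2 .
\]
Since $x_j=y_j+g_j$, we have $\nabla f(x_j)=g_j$ and $f(x_j)=v_j+\frac12\|g_j\|^2$. The method, run on $f$, therefore produces the same points $x_j$. Finally $f(x_0)\leqslant H(y_{-1})\leqslant1$, while (II) gives
\[
f(x_n)\geqslant v_n\geqslant\tfrac{15}{16}(1-\varepsilon)^{n+1}\geqslant\tfrac12\,e^{-0.834\sqrt\kappa\,n}.
\]
This completes the proof.

\begin{thebibliography}{99}\small
\bibitem{Alamo} T.~Alamo, P.~Krupa, D.~Limon, \emph{Restart of accelerated first-order methods with linear convergence under a quadratic functional growth condition}, IEEE Trans. Automat. Control 68 (2023).
\bibitem{AP} J.~M. Altschuler, P.~A. Parrilo, \emph{Acceleration by random stepsizes: hedging, equalization, and the arcsine stepsize schedule}, arXiv:2412.05790.
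\bibitem{Free} J.-F. Aujol, L.~Calatroni, Ch.~Dossal, H.~Labarri\`ere, A.~Rondepierre, \emph{Parameter-free FISTA by adaptive restart and backtracking}, arXiv:2307.14323.
\bibitem{ADLR} J.-F. Aujol, Ch.~Dossal, H.~Labarri\`ere, A.~Rondepierre, \emph{Heavy Ball momentum for non-strongly convex optimization}, arXiv:2403.06930.
\bibitem{ADR} J.-F. Aujol, Ch.~Dossal, A.~Rondepierre, \emph{Convergence rates of the Heavy-Ball method under the \L ojasiewicz property}, Math. Program. 198 (2023).
\bibitem{BT} A.~Beck, M.~Teboulle, \emph{A fast iterative shrinkage-thresholding algorithm for linear inverse problems}, SIAM J. Imaging Sci. 2 (2009).
\bibitem{Drori} Y.~Drori, \emph{The exact information-based complexity of smooth convex minimization}, J. Complexity 39 (2017).
\bibitem{DT} Y.~Drori, A.~Taylor, \emph{On the oracle complexity of smooth strongly convex minimization}, J. Complexity 68 (2022).
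\bibitem{Even} M.~Even, R.~Berthier, F.~Bach, N.~Flammarion, P.~Gaillard, H.~Hendrikx, L.~Massouli\'e, A.~Taylor, \emph{A continuized view on Nesterov acceleration for stochastic gradient descent and randomized gossip}, arXiv:2106.07644.
\bibitem{GSW} B.~Grimmer, K.~Shu, A.~L. Wang, \emph{On randomization in smooth convex optimization and beating the silver exponent}, arXiv:2612.42935.
\bibitem{HZ} C.~He, S.~Zhang, \emph{Heavy-Ball method under randomized schedules}, arXiv:2609.09743.
\bibitem{OptISTA} U.~Jang, S.~Das Gupta, E.~K. Ryu, \emph{Computer-assisted design of accelerated composite optimization methods: OptISTA}, arXiv:2305.15704.
\bibitem{KF} D.~Kim, J.~A. Fessler, \emph{Optimized first-order methods for smooth convex minimization}, Math. Program. 159 (2016).
\bibitem{Kor} G.~Kornowski, \emph{The exponential price of determinism in nonsmooth nonconvex optimization}, arXiv:2609.23837.
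\bibitem{NNG} I.~Necoara, Yu.~Nesterov, F.~Glineur, \emph{Linear convergence of first order methods for non-strongly convex optimization}, Math. Program. 175 (2019).
\bibitem{NY} A.~S. Nemirovsky, D.~B. Yudin, \emph{Problem Complexity and Method Efficiency in Optimization}, Wiley, 1983.
\bibitem{RG} J.~Renegar, B.~Grimmer, \emph{A simple nearly optimal restart scheme for speeding up first-order methods}, Found. Comput. Math. 22 (2022).
\bibitem{THG} A.~B. Taylor, J.~M. Hendrickx, F.~Glineur, \emph{Smooth strongly convex interpolation and exact worst-case performance of first-order methods}, Math. Program. 161 (2017).
\bibitem{ProxITEM} M.~Upadhyaya, D.~Berg Thomsen, A.~Dieuleveut, A.~B. Taylor, \emph{An optimal first-order method for smooth and strongly convex composite optimization and its stationary limit}, arXiv:2605.22929.
\bibitem{VS} B.~Van Scoy, R.~A. Freeman, K.~M. Lynch, \emph{The fastest known globally convergent first-order method for minimizing strongly convex functions}, IEEE Control Syst. Lett. 2 (2018).
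\end{thebibliography}

\end{document}
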